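\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{chunk}[theorem]{}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathsf{RHom}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Thick}{\mathsf{Thick}}
\DeclareMathOperator{\MCM}{MCM}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\h}{H}
\newcommand{\mo}{\mathsf{mod}}
\newcommand{\proj}{\mathsf{proj}}
\newcommand{\Gproj}{\mathsf{Gproj}}
\newcommand{\D}{\mathsf{D}^{\mathsf b}}
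\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\m}{\mathfrak m}
\newcommand{\wh}{\widehat}

\title[Resolving subcategories and complete cotorsion pairs]{Resolving subcategories, complete cotorsion pairs, and approximations of the residue field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative noetherian local ring. We prove that a contravariantly finite resolving subcategory of finitely generated $R$-modules consists of the free modules, of all modules, or, when $R$ is Cohen--Macaulay, of the maximal Cohen--Macaulay modules. R.~Takahashi obtained this classification for henselian Gorenstein rings; we remove both hypotheses. As applications, $R$ has at most two complete hereditary cotorsion pairs of finitely generated modules, and a resolving subcategory of finite type with a nonfree module exists only when $R$ is Cohen--Macaulay of finite Cohen--Macaulay type. Finally, we determine the co-$t$-structures on the bounded derived category of $R$.
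\end{abstract}

\maketitle

\section{Introduction}

Approximating a module by one from a better understood class is a basic technique of representation theory and commutative algebra. M.~Auslander and S.~O.~Smal\o{} \cite{AS} introduced contravariantly finite subcategories in 1980. M.~Auslander and R.-O.~Buchweitz \cite{AB} showed that the category $\MCM(R)$ of maximal Cohen--Macaulay modules is contravariantly finite when $R$ is a Cohen--Macaulay local ring with a canonical module. Over Artin algebras, M.~Auslander and I.~Reiten \cite{AR} related contravariantly finite resolving subcategories to cotorsion pairs and cotilting modules, which provide many examples.

Over a commutative local ring, very few examples are known, and the problem is to find all of them. L.~W.~Christensen, G.~Piepmeyer, J.~Striuli, and R.~Takahashi \cite{CPST} proved that the category $\Gproj(R)$ of finitely generated Gorenstein projective modules is contravariantly finite only if $R$ is Gorenstein or $\Gproj(R)=\proj(R)$. R.~Takahashi \cite[Theorem 1.2]{T} then solved the problem for henselian Gorenstein rings. For other henselian rings, his method applies to subcategories that contain a module $G$ of infinite projective dimension with $\Ext^i_R(G,R)=0$ for $i\gg0$; see \cite[Theorem 1.4]{T}. Recently, K.~Kimura, Y.~Mifune, Y.~Otake, and R.~Takahashi \cite[Theorem 1.3]{KMOT} treated one further subcategory, the thick closure of $R$ and the canonical module in $\MCM(R)$. To our knowledge, the general problem has remained open, even for artinian rings. Our first result solves it for every local ring.

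\begin{theorem}\label{T1} (See \ref{classification})
Let $R$ be a commutative noetherian local ring, and let $\X$ be a contravariantly finite resolving subcategory of $\mo(R)$. Then one of the following holds.
\begin{enumerate}
\item $\X=\proj(R)$.
\item $\X=\mo(R)$.
\item $R$ is Cohen--Macaulay and $\X=\MCM(R)$.
\end{enumerate}
\end{theorem}

The subcategories in (1) and (2) are always contravariantly finite, and the one in (3) is so whenever $R$ has a canonical module. A version for nonlocal rings is given in Corollary \ref{global}. Commutativity cannot be dropped, even for local Artin algebras; see Example \ref{noncommutative}.

S.~Dey, J.~Liu, and X.-S.~Lu \cite{DLL} showed that $\Gproj(R)$ is the left class of a hereditary cotorsion pair in $\mo(R)$ for each Cohen--Macaulay local ring $R$, and they noted that this pair need not be complete. Theorem \ref{T1} shows that completeness is exceptional among all hereditary cotorsion pairs. It also extends the theorem of \cite{CPST} on finite Gorenstein representation type to arbitrary resolving subcategories. Below, $\mathcal I^{<\infty}(R)$ is the category of finitely generated modules of finite injective dimension.

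\begin{theorem}\label{T2} (See \ref{cotorsion} and \ref{finite type})
Let $R$ be a commutative noetherian local ring.
\begin{enumerate}
\item If $\mo(R)$ has a complete hereditary cotorsion pair other than $(\proj(R),\mo(R))$, then $R$ is Cohen--Macaulay and the pair is $(\MCM(R),\mathcal I^{<\infty}(R))$.
\item If a resolving subcategory $\X\neq\proj(R)$ has only finitely many indecomposable modules up to isomorphism, then $R$ is Cohen--Macaulay and $\X=\MCM(R)$.
\end{enumerate}
\end{theorem}

Both theorems rest on a statement about a single extension of the residue field.

\begin{theorem}\label{T3} (See \ref{dichotomy} and \ref{sequence})
Let $R$ be a commutative noetherian local ring with residue field $k$, and let $0\to Y\to X\to k\to0$ be an exact sequence in $\mo(R)$. If $\Ext^i_R(X,Y)=0$ for $i\gg0$, then $X$ has finite projective dimension or $Y$ has finite injective dimension.
\end{theorem}

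The first ingredient of the proof resembles the argument for \cite[Theorem 3.6]{DLL}, which identifies $\Gproj(R)$ with the left orthogonal class of a thick subcategory. There, one approximation is shown to factor every map into the thick subcategory, and its injectivity is then read off from a well-chosen such map. We work with the thick subcategory of the derived category generated by $X$. Every map of large degree from an object of this subcategory to $k$ factors through $X\to k$. When $X$ has infinite projective dimension, well-chosen such maps show that $\Ext^*_R(k,k)$ embeds in $\Ext^*_R(X,k)$. A dual argument applies to $Y$. The second ingredient is a count: the two embeddings together make the Bass numbers of $\RHom_R(X,Y)$ grow faster than is possible for a bounded complex.

Theorem \ref{T3} holds for complexes, and this gives our last result. We write $\sup N$ for the largest $n$ with $\h^n(N)\ne0$.

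\begin{theorem}\label{T4} (See \ref{co-t})
Let $R$ be a commutative noetherian local ring. A co-$t$-structure on $\D(\mo(R))$ with both classes nonzero has, for some integer $a$, one of the forms
\[
(\{M\mid\pd M\le a\},\{N\mid\sup N<-a\}),\qquad
(\{M\mid\depth M>a\},\{N\mid\id N\le a\}).
\]
\end{theorem}

Section 2 fixes notation and states the known results that we use. Section 3 contains the proof of Theorem \ref{T3}. Theorems \ref{T1} and \ref{T2} are deduced in Section 4, and Theorem \ref{T4} in Section 5.

\section{Preliminaries}

Unless stated otherwise, $(R,\m,k)$ is a commutative noetherian local ring and $\wh R$ is its completion. We write $\mo(R)$ for the category of finitely generated modules and $\proj(R)$ for the subcategory of projective ones. For $M\in\mo(R)$, put $\wh M=\wh R\otimes_RM$. Subcategories are full and closed under isomorphisms. The zero module counts as maximal Cohen--Macaulay.

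\begin{chunk}\label{approximations}\textbf{Resolving subcategories and right approximations.}
A subcategory $\X$ of $\mo(R)$ is \emph{resolving} if it contains $\proj(R)$ and is closed under direct summands, extensions, and syzygies. A map $f\colon X\to L$ with $X\in\X$ is a \emph{right $\X$-approximation} if every map from a module in $\X$ to $L$ factors through $f$. When every $L\in\mo(R)$ has one, $\X$ is \emph{contravariantly finite}. These definitions make sense over any noetherian ring.

If $\X$ is resolving, then such an $f$ is surjective, and it splits if and only if $L\in\X$. For $G\in\mo(R)$, let $\add G$ denote the category of summands of finite sums of copies of $G$. It is contravariantly finite, because each $\Hom_R(G,L)$ is finitely generated.
\end{chunk}

\begin{chunk}\label{pairs}\textbf{Cotorsion pairs.}
A \emph{cotorsion pair} in $\mo(R)$ is a pair $(\X,\Y)$ of subcategories, each of which is the $\Ext^1$-orthogonal class of the other on the appropriate side. It is \emph{hereditary} if $\Ext^i_R(\X,\Y)=0$ for all $i>0$; in this case $\X$ is resolving. It is \emph{complete} if each $L\in\mo(R)$ fits into exact sequences
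\[
0\to Y\to X\to L\to0\quad\text{and}\quad 0\to L\to Y'\to X'\to0
\]
with $X,X'\in\X$ and $Y,Y'\in\Y$. The map $X\to L$ is then a right $\X$-approximation.
\end{chunk}

\begin{chunk}\label{minimal}\textbf{Right minimal maps.}
A map $f\colon X\to L$ is \emph{right minimal} if every $\psi\in\End_R(X)$ with $f\psi=f$ is invertible. If $R$ is complete, then for every map $f\colon X\to L$ in $\mo(R)$ there is a decomposition $X=X'\oplus X''$ such that $f|_{X'}$ is right minimal and $f|_{X''}=0$.

Indeed, suppose $f\psi=f$ with $\psi$ not invertible. The commutative module-finite algebra $R[\psi]$ is a product of local rings, and $\psi$ is a nonunit in one of the factors. The idempotent of this factor is a multiple of $1-\psi$, so $f$ vanishes on a nonzero summand of $X$. Now use induction on the number of generators of $X$.
\end{chunk}

\begin{chunk}\textbf{Invariants of complexes.}
Put $\D(R)=\D(\mo(R))$ and $\Ext^n_R(M,N)=\Hom_{\D(R)}(M,N[n])$. The \emph{Betti numbers} and \emph{Bass numbers} of $M\in\D(R)$ are
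\[
\beta_n(M)=\dim_k\Ext^n_R(M,k)\quad\text{and}\quad\mu^n(M)=\dim_k\Ext^n_R(k,M).
\]
As usual,
\begin{gather*}
\pd M=\sup\{n\mid\beta_n(M)\ne0\},\qquad \id M=\sup\{n\mid\mu^n(M)\neq0\},\\
\depth M=\inf\{n\mid\mu^n(M)\ne0\}.
\end{gather*}
We also put $e(M,N)=\sup\{n\mid\Ext^n_R(M,N)\ne0\}$. Thus $e(M,N)<\infty$ if and only if $\RHom_R(M,N)$ lies in $\D(R)$.

A complex $P$ of finitely generated free modules is \emph{minimal} if $\partial P\subseteq\m P$. Each $M\in\D(R)$ has a minimal free resolution $P$, and $\Ext^n_R(M,k)=\Hom_R(P_n,k)$.
\end{chunk}

\begin{chunk}\label{thick}\textbf{Thick subcategories.}
A triangulated subcategory of $\D(R)$ is \emph{thick} if it is closed under direct summands. Let $\Thick(M)$ be the smallest one containing $M$. By a \emph{perfect complex} we mean a bounded complex of finitely generated free modules. If $K$ is perfect, then $M\otimes_RK$ and $\Hom_R(K,M)$ belong to $\Thick(M)$. The long exact sequences of $\Ext$ show that $e(M,N)<\infty$ implies $e(M',N')<\infty$ for all $M'\in\Thick(M)$ and $N'\in\Thick(N)$.
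\end{chunk}

\begin{chunk}\label{formulas}\textbf{Homological formulas.}
Let $M,N\in\D(R)$ be nonzero. The following facts are standard; for (1)--(3), see \cite{Foxby} and \cite[Section A.7]{Chr}.
\begin{enumerate}
\item If $\pd M<\infty$, then $e(M,N)=\pd M+\sup N$.
\item If $\id N<\infty$, then $e(M,N)=\id N-\depth M$. If $N$ is moreover a module, then $\id N=\depth R$.
\item If $e(M,N)<\infty$, then $\mu^n(\RHom_R(M,N))=\sum_i\beta_i(M)\mu^{n-i}(N)$.
\item If $\mo(R)$ contains a nonzero module of finite injective dimension, then $R$ is Cohen--Macaulay. This is Bass's question, settled by the New Intersection Theorem; see \cite{Roberts} and \cite[Section 9.6]{BH}.
\end{enumerate}
Formula (3) comes from $\RHom_R(k,\RHom_R(M,N))\cong\RHom_R(k\otimes^{\mathsf L}_RM,N)$.
\end{chunk}

\begin{chunk}\label{monotone}\textbf{Betti numbers of the residue field.}
Put $b_n=\beta_n(k)$. If $R$ is not regular, then $1=b_0\le b_1\le b_2\le\cdots$. Indeed, by \cite[Section 7.1]{Av} one has
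\[
\sum_nb_nt^n=\prod_{i\ge1}\frac{(1+t^{2i-1})^{\varepsilon_{2i-1}}}{(1-t^{2i})^{\varepsilon_{2i}}}
\]
with integers $\varepsilon_i\ge0$, and $\varepsilon_1,\varepsilon_2\geq1$ when $R$ is not regular. So this series is the product of $(1+t)/(1-t^2)=1/(1-t)$ and a series with nonnegative coefficients.
\end{chunk}

\section{Finite homological dimensions via thick subcategories}

In this section we prove Theorem \ref{dichotomy}, the form of Theorem \ref{T3} for complexes. Products of $\Ext$ classes are compositions in $\D(R)$, with shifts suppressed.

A nonzero element of $\Ext^*_R(k,k)$ may well annihilate $\Ext^*_R(M,k)$ for a module $M$ of infinite projective dimension. The first lemma shows that it is nevertheless detected, in arbitrarily large degrees, by one object of $\Thick(M)$.

\begin{lemma}\label{left detection}
Let $M\in\D(R)$ with $\pd M=\infty$, and let $0\ne u\in\Ext^d_R(k,k)$. There is a perfect complex $K$ such that, for infinitely many $n>0$, some $\alpha\in\Ext^n_R(M\otimes_RK,k)$ satisfies $u\alpha\ne0$.
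\end{lemma}

\begin{proof}
Let $\epsilon\colon F\to k$ be a minimal free resolution with $F_0=R$, and view $u$ as a nonzero map $F_d\to k$. Let $K$ be the subcomplex $F_{\le d}$ of $F$.

The inclusion $F=F_0\otimes_RF\subseteq F\otimes_RF$ has a cokernel that is a bounded below complex of free modules, and $\epsilon$ is a surjective quasi-isomorphism. Hence $\epsilon\otimes\epsilon$ lifts to a chain map
\[
\nu\colon F\otimes_RF\to F\quad\text{with}\quad\nu(r\otimes y)=ry\ \text{ for } r\in F_0,\ y\in F.
\]

Let $P$ be a minimal free resolution of $M$, and take any of the infinitely many $n>0$ with $P_n\ne0$. Choose a nonzero map $p\colon P_n\to k$. It is a chain map $P\to k[n]$, and it lifts along $\epsilon$ to a chain map $\tilde p\colon P\to F[n]$. Let $\alpha$ be the class of the composite
\[
\tilde\alpha\colon P\otimes_RK\xrightarrow{\ \tilde p\otimes1\ }(F\otimes_RK)[n]\xrightarrow{\ \nu\ }F[n].
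\]
The class $u\alpha$ is represented by the map $u\tilde\alpha\colon(P\otimes_RK)_{n+d}\to k$. For $x\in P_n$ and $y\in K_d=F_d$, we have $\tilde p(x)\in F_0$, and therefore
\[
u\tilde\alpha(x\otimes y)=u(\tilde p(x)y)=p(x)u(y).
\]
So $u\tilde\alpha$ is a nonzero map. The complex $P\otimes_RK$ is minimal, so $\Hom_R(P\otimes_RK,k)$ has zero differential. Thus $u\alpha\ne0$.
\end{proof}

\begin{lemma}\label{right detection}
Let $N\in\D(R)$ with $\id N=\infty$, and let $0\ne u\in\Ext^d_R(k,k)$. There is an object $N'\in\Thick(N)$ such that, for infinitely many $n>0$, some $\gamma\in\Ext^n_R(k,N')$ satisfies $\gamma u\ne0$.
\end{lemma}

\begin{proof}
Let $\mathrm{Kos}$ be the Koszul complex on a minimal generating set of $\m$, and put $N_0=\mathrm{Kos}\otimes_RN$. This object lies in $\Thick(N)$ and has homology of finite length. Since $\RHom_R(k,N_0)$ is a nonempty finite sum of shifts of $\RHom_R(k,N)$, we have $\id N_0=\infty$.

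Matlis duality $(-)^\vee$ is a duality on the subcategory of $\D(R)$ of complexes with homology of finite length, and $k^\vee\cong k$. Hence $M=N_0^\vee$ has infinite projective dimension, and $u=v^\vee$ for some nonzero $v\in\Ext^d_R(k,k)$. Apply Lemma \ref{left detection} to $M$ and $v$ to obtain $K$ and the classes $\alpha$. Put
\[
N'=(M\otimes_RK)^\vee\cong\Hom_R(K,N_0)\quad\text{and}\quad\gamma=\alpha^\vee.
\]
Then $N'\in\Thick(N)$, and $\gamma u=\pm(v\alpha)^\vee\ne0$.
\end{proof}

Next we compare growth rates with that of $(b_n)$. Bounds such as (1) below are well known; compare \cite[Section 4.2]{Av}.

\begin{lemma}\label{growth}
Assume that $R$ is not regular.
\begin{enumerate}
\item For each $W\in\D(R)$, there is a constant $C_W$ with $\mu^n(W)\le C_Wb_n$ for all $n\ge0$.
\item There is a constant $C>0$ with $b_{i+j}\le Cb_ib_j$ for all $i,j\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
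Let $\mathrm{Kos}$ be as above, and let $r$ be its length. For $W\in\D(R)$, the homology of $\mathrm{Kos}\otimes_RW$ is a finite-dimensional graded $k$-vector space. Put
\[
h_s(W)=\dim_k\h_s(\mathrm{Kos}\otimes_RW)\quad\text{and}\quad h(W)=\sum_sh_s(W).
\]
The complex $\mathrm{Kos}$ is minimal and $\mathrm{Kos}_0=R$. So the Betti and Bass numbers of $W$ are at most those of $\mathrm{Kos}\otimes_RW$. Filtering the latter complex by its truncations gives
\begin{equation}\label{bounds}
\beta_n(W)\le\sum_sh_s(W)b_{n-s}\quad\text{and}\quad\mu^n(W)\le\sum_sh_s(W)b_{n+s}.
\end{equation}
If $W$ is a module, then $h_s(W)=0$ unless $0\le s\le r$. So \eqref{bounds} and \ref{monotone} yield
\begin{equation}\label{module bound}
\beta_n(W)\le h(W)b_n\quad\text{for } W\in\mo(R).
\end{equation}
Taking $W=\m$ and $c=h(\m)$, we get $b_{n+1}\le cb_n$ for all $n\geq0$.

(1) For $n\ge0$, we have $b_{n+s}\le c^sb_n$ if $s\ge0$, and $b_{n+s}\le b_n$ if $s<0$. Insert this into the second inequality of \eqref{bounds}, whose sum is finite.

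(2) Let $\Omega^i$ be the $i$-th syzygy of $k$ in its minimal free resolution. The minimal free resolution $G$ of $\Omega^i$ has rank $b_{i+t}$ in degree $t\geq0$. Filtering $\mathrm{Kos}\otimes_RG$ by the degree in $G$ gives
\[
h_s(\Omega^i)\le\sum_{t=0}^sb_{i+t}\,h_{s-t}(R).
\]
Summing over $0\le s\le r$, we obtain
\[
h(\Omega^i)\le h(R)\sum_{t=0}^rb_{i+t}\le Cb_i,\quad\text{where } C=h(R)(1+c+\dots+c^r).
\]
By \eqref{module bound}, $b_{i+j}=\beta_j(\Omega^i)\le h(\Omega^i)b_j\le Cb_ib_j$.
\end{proof}

\begin{proposition}\label{extremal}
Assume that $R$ is not regular, and let $A,B\in\D(R)$. If $\beta_n(A)\ge b_n$ and $\mu^n(B)\ge b_n$ for all $n\ge0$, then $e(A,B)=\infty$.
\end{proposition}

\begin{proof}
Otherwise $W=\RHom_R(A,B)$ lies in $\D(R)$. By \ref{formulas} (3) and Lemma \ref{growth}, for each $n\ge0$,
\[
C_Wb_n\ge\mu^n(W)\ge\sum_{i=0}^nb_ib_{n-i}\ge\frac{n+1}{C}\,b_n.
\]
Since $b_n>0$, this is impossible for large $n$.
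\end{proof}

\begin{theorem}\label{dichotomy}
Let $A\xrightarrow{f}k\xrightarrow{g}B\to A[1]$ be an exact triangle in $\D(R)$ with $e(A,B)<\infty$. Then at least one of the following holds.
\begin{enumerate}
\item Every $M\in\D(R)$ with $e(M,B)<\infty$ has finite projective dimension.
\item Every $N\in\D(R)$ with $e(A,N)<\infty$ has finite injective dimension.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $M$ violates (1) and $N$ violates (2). In particular, $R$ is not regular. Fix $d\ge0$ and a nonzero $u\in\Ext^d_R(k,k)$.

First, we show that $uf\ne0$. Take $K$ as in Lemma \ref{left detection}. By \ref{thick}, $e(M\otimes_RK,B)<\infty$. So we can choose $n>e(M\otimes_RK,B)$ and $\alpha\in\Ext^n_R(M\otimes_RK,k)$ with $u\alpha\ne0$. The class $g\alpha$ lies in $\Ext^n_R(M\otimes_RK,B)=0$. Hence $\alpha=f\alpha'$ for some $\alpha'$. Then $uf\alpha'\ne0$, and so $uf\ne0$.

Next, we show that $gu\ne0$. Take $N'$ as in Lemma \ref{right detection}. By \ref{thick}, $e(A,N')<\infty$. Choose $n>e(A,N')$ and $\gamma\in\Ext^n_R(k,N')$ with $\gamma u\ne0$. The class $\gamma f$ lies in $\Ext^n_R(A,N')=0$. Hence $\gamma=\gamma'g$ for some $\gamma'$, and so $gu\ne0$.

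Thus, for every $d\ge0$, both of the $k$-linear maps
\[
\Ext^d_R(k,k)\to\Ext^d_R(A,k)\quad\text{and}\quad\Ext^d_R(k,k)\to\Ext^d_R(k,B)
\]
are injective. Proposition \ref{extremal} now gives $e(A,B)=\infty$, a contradiction.
\end{proof}

\begin{corollary}\label{sequence}
Let $0\to Y\to X\to k\to0$ be exact in $\mo(R)$. If $e(X,Y)<\infty$, then $\pd X<\infty$ or $\id Y<\infty$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{dichotomy} to the triangle $X\to k\to Y[1]\to X[1]$, with $M=X$ and $N=Y$.
\end{proof}

\begin{remark}
The injectivity of $\Ext^*_R(k,k)\to\Ext^*_R(A,k)$ is the analogue for complexes of the condition that defines G.~Levin's large homomorphisms \cite{Levin}. Modules whose Betti numbers grow as fast as those of $k$ were studied by L.~L.~Avramov \cite{Av96}. The calculation in Lemma \ref{left detection} isolates one term of the action of the Hopf algebra $\Ext^*_R(k,k)$ on a tensor product. For related uses of the Yoneda algebra in detecting finite homological dimensions, see the work of L.~L.~Avramov and S.~B.~Iyengar \cite{AI} and of L.~Ferraro \cite{Ferraro}.
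\end{remark}

\section{Characterizations of contravariantly finite resolving subcategories}

Here we deduce Theorems \ref{T1} and \ref{T2}; see \ref{classification}, \ref{cotorsion}, and \ref{finite type}. For a resolving subcategory $\X$ of $\mo(R)$, put
\[
\Y_\X=\{N\in\mo(\wh R)\mid\Ext^i_{\wh R}(\wh M,N)=0\text{ for all }M\in\X\text{ and }i>0\}.
\]

The next lemma is a form of Wakamatsu's lemma that requires no henselian hypothesis. The device of completing an approximation in order to make it minimal appears in \cite{CPST}.

\begin{lemma}\label{wakamatsu}
Let $\X$ be a resolving subcategory of $\mo(R)$, and let $f\colon X\to L$ be a right $\X$-approximation. There is an exact sequence
\[
0\to Y\to X'\xrightarrow{f'}\wh L\to0
\]
in which $X'$ is a direct summand of $\wh X$, the map $f'$ is the restriction of $\wh f$, and $Y\in\Y_\X$.
\end{lemma}

\begin{proof}
By \ref{minimal}, write $\wh X=X'\oplus X''$ with $f'=\wh f|_{X'}$ right minimal and $\wh f|_{X''}=0$. Let $j\colon X'\to\wh X$ and $\pi\colon\wh X\to X'$ be the inclusion and the projection, so that $\wh f=f'\pi$. Put $Y=\Ker f'$.

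Since $\X$ is closed under syzygies, it is enough to prove $\Ext^1_{\wh R}(\wh M,Y)=0$ for $M\in\X$. By flat base change, $\Hom_{\wh R}(\wh M,f')$ is surjective. So it remains to show that $\Ext^1_{\wh R}(\wh M,f')$ is injective.

Let $Z$ be the kernel of $\Ext^1_R(M,f)$, and let $\xi_1,\dots,\xi_s$ generate it. The class $\xi=(\xi_1,\dots,\xi_s)\in\Ext^1_R(M^s,X)$ is represented by an exact sequence
\[
0\to X\xrightarrow{\iota}E\to M^s\to0,
\]
and $E\in\X$. As $f\xi=0$, we have $f=q\iota$ for some $q\colon E\to L$. As $f$ is a right $\X$-approximation, $q=f\sigma$ for some $\sigma\colon E\to X$. The endomorphism $\varphi=\sigma\iota$ of $X$ satisfies $f\varphi=f$. It also annihilates $Z$, because $\iota\xi=0$. By flatness, $\wh\varphi$ annihilates the kernel $\wh R\otimes_RZ$ of $\Ext^1_{\wh R}(\wh M,\wh f)$.

Put $\psi=\pi\wh\varphi j$. Then $f'\psi=\wh f\wh\varphi j=f'$, so $\psi$ is invertible. Let $\eta\in\Ext^1_{\wh R}(\wh M,X')$ satisfy $f'\eta=0$. Then $j\eta\in\wh R\otimes_RZ$, whence $\psi\eta=0$. Therefore $\eta=0$.
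\end{proof}

The following result needs an approximation of the residue field only. It removes from \cite[Theorem 1.4]{T} both the henselian hypothesis and the vanishing of $\Ext^i_R(G,R)$.

\begin{proposition}\label{test}
Let $\X\ne\proj(R)$ be a resolving subcategory of $\mo(R)$, and let $X\to k$ be a right $\X$-approximation. Then every $N\in\mo(\wh R)$ with $\Ext^i_{\wh R}(\wh X,N)=0$ for $i\gg0$ has finite injective dimension. The same holds for every $N\in\mo(R)$ with $\Ext^i_R(X,N)=0$ for $i\gg0$.
\end{proposition}

\begin{proof}
The second assertion follows from the first by completion. Take the sequence $0\to Y\to X'\to k\to0$ of Lemma \ref{wakamatsu}. If $Y=0$, then $k$ is a summand of $\wh X$, and the claim is clear.

Assume $Y\ne0$, and choose a nonfree module $M\in\X$. Since $Y\in\Y_\X$, we have $e(\wh M,Y)\le0$. If $\pd\wh M$ were finite, then \ref{formulas} (1) would give $e(\wh M,Y)=\pd\wh M>0$. Hence $\pd\wh M=\infty$.

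As $X'$ is a summand of $\wh X$, we also have $e(X',Y)\le0$. So Theorem \ref{dichotomy} applies over $\wh R$ to the triangle $X'\to k\to Y[1]\to X'[1]$. Its alternative (1) fails for $\wh M$. Thus alternative (2) holds, and it gives the claim.
\end{proof}

\begin{theorem}\label{classification}
Let $\X$ be a contravariantly finite resolving subcategory of $\mo(R)$. Then $\X=\proj(R)$, or $\X=\mo(R)$, or $R$ is Cohen--Macaulay and $\X=\MCM(R)$.
\end{theorem}

\begin{proof}
Assume $\X\ne\proj(R)$. By Proposition \ref{test}, every module in $\Y_\X$ has finite injective dimension.

For each $L\in\mo(R)$, choose a right $\X$-approximation $f$ of $L$, and let
\begin{equation}\label{special}
0\to Y_L\to X'_L\to\wh L\to0
\end{equation}
be the sequence given by Lemma \ref{wakamatsu}. If \eqref{special} splits, then $\wh f$ splits. In that case the class of $f$ in $\Ext^1_R(L,\Ker f)$ vanishes by faithful flatness, and so $L\in\X$.

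Suppose first that $\Y_\X=0$. Then \eqref{special} splits for every $L$, and hence $\X=\mo(R)$.

Suppose now that $\Y_\X$ contains a nonzero module $N$. By \ref{formulas} (4), the ring $\wh R$ is Cohen--Macaulay, and so is $R$. For each nonzero $M\in\X$, \ref{formulas} (2) gives
\[
\depth R-\depth M=e(\wh M,N)\le0.
\]
Thus $\X\subseteq\MCM(R)$. Conversely, let $L\in\MCM(R)$. Since $\id Y_L<\infty$, the same formula gives $\Ext^1_{\wh R}(\wh L,Y_L)=0$. So \eqref{special} splits, and $L\in\X$.
\end{proof}

\begin{corollary}\label{cotorsion}
Let $(\X,\Y)$ be a complete hereditary cotorsion pair in $\mo(R)$. Then either $(\X,\Y)=(\proj(R),\mo(R))$, or $R$ is Cohen--Macaulay and $(\X,\Y)=(\MCM(R),\mathcal I^{<\infty}(R))$.
\end{corollary}

\begin{proof}
By \ref{pairs}, $\X$ is resolving and contravariantly finite. If $\X=\proj(R)$, then $\Y=\mo(R)$. If $\X=\mo(R)$, then the modules in $\Y$ are injective and $R$ embeds in one of them. This forces $R$ to be artinian, so that $\X=\MCM(R)$.

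By Theorem \ref{classification}, we may thus assume that $R$ is Cohen--Macaulay and $\X=\MCM(R)$. Then $\mathcal I^{<\infty}(R)\subseteq\Y$ by \ref{formulas} (2). The reverse inclusion holds because $\X$ contains a syzygy of $k$.
\end{proof}

\begin{corollary}\label{finite type}
Let $\X\ne\proj(R)$ be a resolving subcategory of $\mo(R)$ with only finitely many indecomposable modules up to isomorphism. Then $R$ is Cohen--Macaulay and $\X=\MCM(R)$. In particular, $R$ has finite Cohen--Macaulay type.
\end{corollary}

\begin{proof}
We have $\X=\add G$ for some module $G$, so $\X$ is contravariantly finite by \ref{approximations}. In view of Theorem \ref{classification}, only the case $\X=\mo(R)$ needs attention. Choose $n$ such that $\m^n$ annihilates the largest finite length submodule of $G$. Since $R/\m^{n+1}\in\add G$, we get $\m^n=\m^{n+1}$, and so $\m^n=0$. Hence $R$ is artinian and $\X=\MCM(R)$.
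\end{proof}

\begin{corollary}\label{global}
Let $R$ be any commutative noetherian ring, and let $\X$ be a contravariantly finite resolving subcategory of $\mo(R)$. There are disjoint sets $U$ and $V$ of maximal ideals, with $R_\m$ Cohen--Macaulay for $\m\in V$, such that
\[
\X=\{L\mid L_\m\text{ is free for }\m\in U,\text{ and }L_\m\in\MCM(R_\m)\text{ for }\m\in V\}.
\]
\end{corollary}

\begin{proof}
For a maximal ideal $\m$, let $\X_\m$ consist of the summands of the modules $M_\m$ with $M\in\X$. It is a resolving subcategory of $\mo(R_\m)$; this is also recorded in \cite[Lemma 3.2]{DT}. Indeed, closure under syzygies is clear. For extensions, after adding complementary summands one only has to treat a class in $\Ext^1_{R_\m}(M_\m,N_\m)$ with $M,N\in\X$. Such a class is a unit multiple of a localized one, so its middle term lies in $\X_\m$.

A right $\X$-approximation $f\colon X\to L$ localizes to a right $\X_\m$-approximation, and every module in $\mo(R_\m)$ is of the form $L_\m$. So $\X_\m$ is one of the subcategories in Theorem \ref{classification}. Finally, $f$ splits if and only if every $f_\m$ splits. Thus $L\in\X$ if and only if $L_\m\in\X_\m$ for all $\m$.
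\end{proof}

\begin{remark}
(1) Taking $\X=\Gproj(R)$ and $N=R$ in Proposition \ref{test} recovers the theorem of \cite{CPST} quoted in the introduction. The same argument applies to any left orthogonal class. Let $\mathcal S\subseteq\mo(R)$ contain a module of infinite injective dimension, and put
\[
\X=\{M\in\mo(R)\mid\Ext^i_R(M,\mathcal S)=0\text{ for all } i>0\}.
\]
Then $k$ has a right $\X$-approximation if and only if $\X=\proj(R)$.

(2) Let $R$ be Cohen--Macaulay but not Gorenstein, with canonical module $\omega$. The thick closure $\mathcal W$ of $R$ and $\omega$ in $\MCM(R)$ is resolving and contains a nonfree module. By Theorem \ref{classification} and \cite{AB}, $\mathcal W$ is contravariantly finite if and only if $\mathcal W=\MCM(R)$. For complete rings, compare \cite[Theorem 1.3]{KMOT}.

(3) We do not determine for which Cohen--Macaulay local rings without a canonical module $\MCM(R)$ is contravariantly finite, nor which pairs $(U,V)$ occur in Corollary \ref{global}.
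\end{remark}

Commutativity enters through the tensor products in Lemma \ref{left detection} and through \ref{formulas} (3). The next example shows that it is needed.

\begin{example}\label{noncommutative}
Let $\Lambda=k\langle x,y\rangle/(x^2,y^2,yxy)$. This is a local algebra with basis $1,x,y,xy,yx,xyx$. The left annihilator of $x$ is $\Lambda x$, and its right annihilator is $x\Lambda$. So the three-dimensional left module $M=\Lambda x$ has the free resolution
\[
\cdots\xrightarrow{\cdot x}\Lambda\xrightarrow{\cdot x}\Lambda\to M\to0.
\]
From it one reads off $\Ext^1_\Lambda(M,\Lambda)=0$ and $\Ext^1_\Lambda(M,M)\cong k$. The latter space is spanned by the class of $0\to M\to\Lambda\to M\to0$.

An extension between modules in $\add(\Lambda\oplus M)$ is therefore given by a matrix over $k$. Diagonalizing the matrix shows that the middle term lies in $\add(\Lambda\oplus M)$. This subcategory is thus resolving and contravariantly finite. It contains the nonfree module $M$, but it does not contain $k$.
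\end{example}

\section{Co-$t$-structures via the residue field}

Co-$t$-structures, also called weight structures, were introduced by D.~Pauksztello \cite{Pauk} and M.~V.~Bondarko \cite{Bon}. They are the triangulated counterpart of complete hereditary cotorsion pairs. We finish by proving Theorem \ref{T4}.

\begin{chunk}\textbf{Co-$t$-structures.}
A \emph{co-$t$-structure} on $\D(R)$ is a pair $(\A,\B)$ of additive subcategories, closed under direct summands, with the following properties.
\begin{enumerate}
\item $\A[-1]\subseteq\A$, $\B[1]\subseteq\B$, and $\Hom_{\D(R)}(\A,\B)=0$.
\item Each $L\in\D(R)$ lies in an exact triangle $A\to L\to B\to A[1]$ with $A\in\A$ and $B\in\B$.
\end{enumerate}
Each class is then the $\Hom$-orthogonal of the other. Together with (1), this gives
\begin{equation}\label{orthogonal}
\begin{aligned}
\A&=\{M\mid e(M,N)<0\text{ for all }N\in\B\},\\
\B&=\{N\mid e(M,N)<0\text{ for all }M\in\A\}.
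\end{aligned}
\end{equation}
\end{chunk}

\begin{theorem}\label{co-t}
Let $(\A,\B)$ be a co-$t$-structure on $\D(R)$ with $\A\ne0$ and $\B\ne0$. Then there is an integer $a$ for which one of the following holds.
\begin{enumerate}
\item $\A=\{M\mid\pd M\le a\}$ and $\B=\{N\mid\sup N<-a\}$.
\item $\A=\{M\mid\depth M>a\}$ and $\B=\{N\mid\id N\le a\}$.
\end{enumerate}
The pairs in {\rm(1)} are always co-$t$-structures. Those in {\rm(2)} are co-$t$-structures when $R$ has a dualizing complex.
\end{theorem}

\begin{proof}
Choose a triangle $A\to k\to B\to A[1]$ with $A\in\A$ and $B\in\B$. By \eqref{orthogonal} and Theorem \ref{dichotomy}, either all objects of $\A$ have finite projective dimension, or all objects of $\B$ have finite injective dimension.

In the first case, \ref{formulas} (1) gives $\pd M+\sup N<0$ for all nonzero $M\in\A$ and $N\in\B$. As both classes are nonzero, $\pd M$ attains a largest value $a$ on $\A$. The same formula and \eqref{orthogonal} show that $\B=\{N\mid\sup N<-a\}$. They then show that every $M$ with $\pd M\le a$ lies in $\A$. This proves (1).

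In the second case, \ref{formulas} (2) gives $\id N<\depth M$ for all nonzero $M\in\A$ and $N\in\B$. Hence $\id N$ attains a largest value $a$ on $\B$. The same formula and \eqref{orthogonal} show that $\A=\{M\mid\depth M>a\}$. They then show that every $N$ with $\id N\le a$ lies in $\B$. This proves (2).

It remains to prove existence. For the pair in (1), orthogonality follows from \ref{formulas} (1). If $P$ is a minimal free resolution of $L$, then $P_{\le a}\to P\to P/P_{\le a}$ provides the required triangle. If $D$ is a normalized dualizing complex, then the duality $(-)^\dagger=\RHom_R(-,D)$ satisfies $\id M^\dagger=\pd M$ and $\sup M^\dagger=-\depth M$. So it carries the pair $(\A,\B)$ in (1) to the pair $(\B^\dagger,\A^\dagger)$ in (2).
\end{proof}

\end{document}
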